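# Sierksma's conjecture in the plane for large $q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sierksma's conjecture of 1979 says that any $(d+1)(q-1)+1$ points in $\mathbb R^d$ have at least $((q-1)!)^d$ Tverberg partitions into $q$ parts. We prove it for $d=2$ and all sufficiently large $q$, whether or not $q$ is a prime power. We also show that every extremal set in general position carries three disjoint complete graphs $K_{q-1}$ whose edges are used by none of its Tverberg partitions. The proof combines a stability result with an index count for a random vector field.

## 1 Introduction

By Tverberg's theorem [16], every set $X$ of $(d+1)(q-1)+1$ points in $\mathbb R^d$ splits into $q$ parts whose convex hulls share a point. Let $T(X)$ be the number of these unordered *Tverberg partitions*. Sierksma [14] conjectured that
$$T(X)\ge((q-1)!)^d.$$
Equality holds for $d+1$ tight clusters of $q-1$ points around one central point. Many other extremal sets were found by White [18] and by Bukh, Loh and Nivasch [6]. See [1] for a survey.

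Vučić and Živaljević [17] and Hell [9] proved roughly the square root of the conjectured bound for prime powers $q$. Bounds for arbitrary $q$ are due to Hell [10] and to M. and P. Blagojević [3]. Asymptotically sharp bounds are announced in the recent preprint [19]. The first non-trivial exact case was obtained by means of constraint graphs.

**Theorem 1** (Hell [11]). *Seven points in the plane have at least four Tverberg partitions into three parts.*

Soberón [15] gave an elementary proof, and a preprint of Na [13] treats nine points in $\mathbb R^3$. As far as we know, there has been no dimension $d\ge2$ in which the conjecture was known for infinitely many $q$. We settle all but finitely many planar cases.

**Theorem 2.** *There is a $q_0$ such that for all $q\ge q_0$, every set $X$ of $3q-2$ points in the plane satisfies $T(X)\ge((q-1)!)^2$.*

The proof also gives information on the case of equality.

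**Theorem 3.** *Let $q\ge q_0$, and let $X$ be a set of $3q-2$ points in general position with $T(X)=((q-1)!)^2$. Then $X$ consists of one point and three classes of size $q-1$ such that no part of any Tverberg partition contains two points of the same class.*

**On the proof.** We first show that a set with few Tverberg partitions is close to three clusters. We then remove a suitable point $v$ and give the remaining points three colors, as in the colored Tverberg theorem of [4]. There are $((q-1)!)^2$ partitions of $X-v$ into rainbow triangles. If the triangles of such a partition have a common point, then $v$ can usually be inserted.

Let $D$ be the fraction of partitions without a common point. We repair these at a zero of a vector field, and recover almost all of the loss $D$. If $D>0$, a positive proportion of them can be repaired in a second way, which gives more than $((q-1)!)^2$ Tverberg partitions. Since $D$ may be as small as a negative power of $q$, all errors have to be small relative to $D$. The vector field is modeled on tropical convexity, where Gaubert and Meunier [8] proved the analogue of Sierksma's conjecture.

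Section 2 describes sets that are close to three clusters. Section 3 introduces the vector field and states two counting lemmas. Theorems 2 and 3 are proved in Section 4. The counting lemmas are proved in Section 5, and the stability result in Section 6.

## 2 Preliminaries

Put $k=q-1$, so that $|X|=3k+1$. Indices and colors are taken in $\mathbb Z_3$, and arcs of directions run counterclockwise.

**General position.** We assume that the coordinates of $X$ are algebraically independent. This is no loss for Theorem 2, as a sufficiently small perturbation creates no new Tverberg partition. The segments spanned by $X$ cut the plane into *cells*. A *vertex* of this arrangement is a crossing of two segments or a point of $X$. Its *ends* are the four endpoints, respectively the point itself.

**Indices.** Let $e_0,e_1,e_2$ be the unit vectors of $\mathbb R^3$, and let $\mathbf 1$ be their sum. We identify $\mathbb R^3/\mathbb R\mathbf 1$ with the plane, with $e_i$ at angle $2\pi i/3$.

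Let $\Theta$ be a triangle with sides $0,1,2$ in counterclockwise order. Let $F$ assign to each cell in $\Theta$ an integer vector with coordinate sum $3k+1$. Assume that the segment between the values on two neighboring cells avoids $\mathbb R\mathbf 1$. The *index* of a vertex is the winding number of $F$ around it.

If $F_i\le k$ along side $i$ for each $i$, then the indices add up to $1$. At a vertex of non-zero index,
$$\text{for every } i,\text{ some adjacent cell has } F_i\ge k+1. \tag{1}$$
Suppose that $F$ jumps by fixed vectors $J,J'$ across two crossing segments, in the normal directions $n,n'$. Then
$$\text{the index is } 0 \text{ or the sign of } \det(n,n')\det(J,J'). \tag{2}$$

**Three clusters.** The following is proved in Section 6.

**Proposition 4.** *Let $\varepsilon>0$, and let $k$ be sufficiently large. If $T(X)\le(k!)^2$, then the plane is covered by three closed half-planes $H_i'$ with a common boundary point, each containing at most $(1+\varepsilon)k$ points of $X$.*

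Until the end of Section 5 we consider a sequence of sets $X$ with $k\to\infty$ and $T(X)\le(k!)^2$. We pass to subsequences freely. Proposition 4 applies with some $\varepsilon\to0$, and we may take $\varepsilon\ge k^{-1/4}$.

Shrink each $H_i'$ by a translation to a half-plane $H_i$ with at most $k-1$ points, losing $O(\varepsilon k)$ points. We choose its boundary to avoid all vertices. The complement of $H_0\cup H_1\cup H_2$ is an open triangle $\Theta$. Its side $i$ lies on $\partial H_i$, and we number the sides counterclockwise.

Let $Z_i'$ consist of the points of $X\cap H_i$ that lie in no $H_j'$ with $j\neq i$. Then $|Z_i'|=(1-O(\varepsilon))k$. From any $p\in\Theta$, the set $Z_i'$ is seen through side $i$. For the moment we give it color $i$.

An *edge* is a directed segment $xy$ with $\operatorname{col}y=\operatorname{col}x+1$. Its *kind* is the third color. It is *good* at $p$ if $p$ lies to its left, and *reversed* if $p$ lies to its right. If $p\in\Theta\cap H_i'$, then $Z'_{i+1}\cup Z'_{i+2}$ lies in a half-plane through $p$. Hence:
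$$\text{at each } p\in\Theta \text{ there is an } i \text{ such that no edge in } Z'_{i+1}\times Z'_{i+2} \text{ is reversed.} \tag{3}$$
A cell in $\Theta$ is *tame* if at most $\varepsilon^{2/3}k^2$ edges between the sets $Z_i'$ are reversed on it. A point is tame if all cells touching it are tame.

**Zones.** Let $Z_i\subset Z_i'$ have size $(1-o(1))k$, and let $p\in\Theta$. The directions opposite to the points of $Z_i$ span an arc, called *zone* $i$. The three zones are disjoint.

Let $\varphi$ be the step function of the angle which increases by $1/|Z_i|$ at each of these directions. We normalize it to run from $i+1$ to $i+2$ modulo $3$ across zone $i$. Thus $\varphi(\theta+2\pi)=\varphi(\theta)+3$. A colored point $x$, seen from $p$, has the *displacement*
$$d(x)=\varphi(x)-\operatorname{col}x\in\mathbb R/3\mathbb Z .$$
We write $|d(x)|$ for its distance from $0$. For $x\in Z_i'$, this is the fraction of a neighboring set $Z_{i\pm1}$ with which $x$ forms reversed edges.

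**Lemma 5.** *Color a subset of $X$ so that no point of color $i$ lies in $H_{i+1}\cap H_{i+2}$, and let $0<\rho\le0.9$. There are six lists of points, the $\rho$-lists, such that in every tame cell the set $\{x:|d(x)|\ge\rho\}$ is a union of initial segments of these lists.*

*Proof.* Consider color $0$. There are $z_1\in Z_1$ and $z_2\in Z_2$, depending on $p$, such that $|d(x)|\ge\rho$ exactly on the arc from the direction $p-z_2$ to the direction $p-z_1$. The edge $z_1z_2$ is good, since otherwise $\Omega(k^2)$ edges would be reversed. So this arc is the union of the right side of the directed line $pz_2$ and the left side of $pz_1$.

Suppose that $x=p+\alpha(p-z_2)+\beta(z_1-p)$ with $\alpha,\beta\ge0$. If $x\in H_2$, then $1+\alpha-\beta<0$, and this implies $x\in H_1$. Hence $x\notin H_2$. The symmetric statement holds as well. So every $x$ with $|d(x)|\ge\rho$ is right of $pz_2$ and outside $H_2$, or left of $pz_1$ and outside $H_1$.

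As $p$ varies, the lines $pz_2$ all have the same number of points of $Z_2$ on their right. Two of them therefore cannot cross outside $H_2$, and their right sides are nested there. This orders the points of color $0$ outside $H_2$. The other five lists are defined in the same way. ∎

Apply Lemma 5 to the sets $Z_i=Z_i'$ with $\rho=\varepsilon^{1/3}$. In a single tame cell, only $O(\varepsilon^{1/3}k)$ of their points have $|d|\ge\rho$. By the lemma, the same bound holds for all tame cells together. Let $E$ consist of these points and of the points in no $Z_i'$.

From now on $Z_i=Z_i'\setminus E$, and $\varphi$ refers to these sets. Their elements are the *core points*. There is a $\delta=O(\varepsilon^{1/3})$ such that $|E|\le\delta k$, and at tame points each core point forms reversed edges with at most $\delta k$ core points. We take $\delta\ge\varepsilon^{1/3}$ and put $\xi=\delta^{1/10}$.

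At a tame point, a point of $Z_i$ with $2\delta k$ points of $Z_i$ on either side has displacement $0$. Consequently
$$\varphi(\theta)\in[i+\xi,\,i+1-\xi]\quad\Longrightarrow\quad\varphi(\theta+\pi)=i+2. \tag{4}$$

**Types.** A *cut* of zone $i$ is a value $i+1+a_i$ of $\varphi$ with $a_i\in[2\xi,1-2\xi]$. Three cuts $a=(a_0,a_1,a_2)$ divide the directions into three arcs. A point has *$a$-type* $i$ if it lies in the arc which contains the value $\varphi=i$. The positions $p$ at which a given point $x$ passes a given cut lie on one segment from $x$ to a core point. We also call this segment a cut of $x$.

**Lemma 6.** *Let $p$ move along a generic segment in $\Theta$ with a tame endpoint. There is an ordering of $\mathbb Z_3$ by heights $h_i\in\{0,1,2\}$ such that:*

1. *Every change of an $a$-type along the way lowers the height.*
2. *If a point starts with $a$-type $i$, and at a tame final position has $\varphi\in[i+1+\xi,\,i+2-\xi]$, then $h_i=2$.*

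*Proof.* Let $z_j\in Z_j$ be the point opposite to the cut of zone $j$. It depends on $p$, but its side of the line of motion does not, because that side is determined by the number of points of $Z_j$ on the left.

A point $x$ passes the cut when $p$ crosses $xz_j$. It then goes from type $j+1$ to type $j+2$ if $z_j$ is on the right, and the other way if $z_j$ is on the left. So we require $h_{j+1}>h_{j+2}$ exactly when $z_j$ is on the right. The three points $z_j$ surround the tame endpoint, so both sides occur and the requirements are consistent.

For the second claim, let $x$ be on the left, say. It passes the cut of zone $i+2$, so $h_i>h_{i+1}$. At the final position, the arc from this cut to $x$ lies on the left. It contains $z_{i+1}$, which has displacement $0$. Thus $h_i>h_{i+2}$. ∎

**Lemma 7.** *Let $V\subset E$. Color $X\setminus V$ so that color $i$ occurs at most $k-|V\cap H_i|$ times, and fix cuts $a$. Then there are $p^*\in\Theta$ and $v\in V$ with the following properties. Coloring $V-v$ by its $a$-types at $p^*$ gives $k$ points of each color in $X-v$. Either $p^*=v$, or $p^*$ is a generic point on a cut of $v$.*

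*Proof.* Let $F_i$ count the points of $a$-type $i$ in $V$ and the points of color $i$ outside $V$. If $p$ is on side $i$, then the arc from $Z_{i+1}$ to $Z_{i+2}$ points away from $H_i$. Therefore
$$\text{on side } i,\text{ every } x \text{ with } |\varphi(x)-i|<1 \text{ lies in } H_i. \tag{5}$$
So $F_i\le k$ on side $i$, and some vertex has non-zero index. If this vertex is a point $v\in V$, the claim follows from (1).

Otherwise it is a crossing of cuts of two points $v,y$ in different zones. Say $v$ takes the types $0,1$ and $y$ takes the types $1,2$. By (1), the other points contribute $(k,k-1,k)$. Move slightly along the cut of $v$ to the side where $y$ has type $1$. ∎

A point of $H_{i+1}\cap H_{i+2}$ always has $\varphi\in[i+1,i+2]$, and so never has type $i$. Thus Lemma 5 applies to colorings by types.

Use Lemma 7 with $V=E$ and $a=(\frac12,\frac12,\frac12)$. This gives a point $v_0$ and a coloring $\chi_0$ of $X-v_0$.

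*All but $O(\varepsilon k)$ points of each $Z_j'$ have color $j$ in $\chi_0$.* To see this, take $i$ from (3) at $p^*$. The sets $Z'_{i+1}$ and $Z'_{i+2}$ have $\varphi\in[i+1,i+2]$, and the first precedes the second. So neither receives color $i$, and one of them keeps its color entirely. The claim follows, since each color has $k$ points.

## 3 A random vector field

Fix a point $v\in E$ and a coloring of $Y=X-v$ by types, with $k$ points of each color. We assume that it agrees with $\chi_0$ except on at most $L_1$ points of $E$, where $L_1$ is a constant. Fix also a set $V\subset E$ of bounded size. The points of $V-v$ are called *leading*. These data are chosen in Section 4.

**Random data.** We make the following independent choices, and denote their collection by $\omega$.

- A uniformly random partition $R$ of $Y$ into $k$ rainbow triangles. There are $(k!)^2$ of these. The other two vertices of the triangle of $x$ are its *partners*.
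- A uniformly random cut of zone $\operatorname{col}x$ for each $x\in Y$, and three uniformly random cuts for $v$. We write $t=t(p)$ for the resulting type of $v$.
- For each $x\in Y$, a number $\xi_x\in[2\xi,\sqrt\xi]$ with density proportional to $1/\xi_x$.

A triangle of $R$ *contains* $p$ if none of its edges is reversed at $p$. Let $K(R)$ be the set of points contained in all triangles of $R$, and put
$$D=\Pr[K(R)=\emptyset].$$
By Helly's theorem, $K(R)=\emptyset$ is witnessed by three triangles. Hence $D=0$ or $D\ge k^{-6}$.

We now regard $d(x)$ as a real number. It is taken in the interval of length $3$ that contains $[-1,1]$ and ends at the cut of $x$. For an edge $xy$ with $\operatorname{col}x=i$, lift the angles of $x$ and $y$ so that $\varphi$ takes the values $i+d(x)$ and $i+1+d(y)$. The edge is *stretched* if the second angle exceeds the first by more than $\pi$. The three angle differences in a triangle add up to $2\pi$, so a triangle without stretched edges contains $p$.

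The *drifts* of $x$ and $y$ along $xy$ are $\max(-d(x),0)$ and $\max(d(y),0)$. By (4), a stretched edge in a tame cell satisfies
$$d(x)\ge\xi\ \Rightarrow\ d(y)\ge1,\qquad d(y)\le-\xi\ \Rightarrow\ d(x)\le-1. \tag{6}$$

For $j\ne\operatorname{col}x$, the points of $Z_j$ have *ranks* $1/|Z_j|,2/|Z_j|,\dots,1$ with respect to $x$. The edge between $x$ and a point of $Z_j$ is stretched exactly when the drift of $x$ is at least the rank. For $x\notin H_j$, the ranks follow the order in which $x$ sees $Z_j$. For $x\in H_j$, the point $x$ is never inside zone $j$, and any order will do.

An edge of $R$ is *safe* if it joins a leading point to a core point of rank in $[0.7,0.8)$.

**Modes and moves.** Fix a constant $0<c\le0.01$. Each edge of $R$ that is not safe becomes *wild* with probability $c$, independently. All other edges are *normal*. Every edge has a *preferred* end and a *threshold* at each end.

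- On a normal edge, the threshold of $x$ is $\xi_x$. The preferred end is given by Lemma 8.
- On a wild edge, the preferred end is chosen by a fair coin. The thresholds are uniformly random ranks, in $[0.7,0.8)$ for a leading point and in $[0.8,0.9]$ for any other point.

Given $p$, an end $x$ of an edge of $R$ *moves* in each of the following cases:

- its drift is at least $1-\xi_x$, in which case we call $x$ *forced*;
- the edge is stretched, and the drift of $x$ reaches its threshold;
- the edge is stretched, neither drift reaches its threshold, and $x$ is preferred.

A move of $x$ on an edge of kind $\kappa$ has the value $e_\kappa-e_{\operatorname{col}x}$. Note that every stretched edge has a move. Our vector field is
$$F=k\mathbf 1+e_t+\sum(\text{values of all moves}).$$

A *leg* of $x$ is a segment from $x$ to a core point on which $x$ passes a cut, reaches a threshold, or becomes forced. Between tame cells, (4) and (6) leave only the following jumps of $F$.

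- Across an edge of $R$ without a forced end, one end starts to move.
- Across a threshold leg or a forcing leg of $x$, the point $x$ may start to move. If the other, preferred end stops moving at the same time, we call the leg a *handover to $x$*.
- Across a cut of $x\in Y$, the move of $x$ passes from one of its edges to the other. A partner of $x$ in zone $\operatorname{col}x$ may also start or stop moving.
- Across a cut of $v$, the type $t$ changes.

Each of these jumps leaves one coordinate of $F$ unchanged.

**Lemma 8.** *Given $\omega$, the preferred ends of normal edges can be chosen so that no normal handover to a point $x$ occurs at a tame point with $t=\operatorname{col}x$.*

*Proof.* Let $xy$ have colors $0,1$, and suppose that both choices fail. Then there is a tame point $p$ with $t=0$ on the threshold leg $xb$, where $y$ is below its threshold. There is also a tame point $p'$ with $t=1$ on the threshold leg $ay$, where $x$ is below its threshold. The edge $xy$ is stretched at both points.

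By (6), the edge $xb$ is good at $p'$ and the edge $ay$ is good at $p$. So both $a$ and $b$ lie to the left of the line from $p'$ to $p$. At $p$ we have $d(b)=0$, so $ab$ is good and the arc from $a$ to $b$ lies on the left. This arc contains the cut of $v$ in zone $2$. The proof of Lemma 6, applied to the cuts of $v$, gives $h_0>h_1$. Hence $t$ cannot go from $1$ to $0$, a contradiction. ∎

**Lemma 9.** *We have $F_i\le k$ along side $i$. With probability at least $1-e^{-k^{1/3}}$, the following also hold.*

1. *In every cell that is not tame, $R$ has a reversed edge.*
2. *In every tame cell there are $O(\delta k)$ moves.*
3. *All indices are defined, and every vertex of non-zero index is tame.*

*Proof.* Let $p$ be on side $i$. By (5), the half-plane $H_i$ contains every point of color $i$ that does not move. It also contains $v$ if $t=i$, and every point that moves with positive drift on an edge of kind $i$. If a preferred end moves on such an edge, then both lifted values of $\varphi$ lie in $(i,i+3)$ and the angles differ by more than $\pi$. So one of the two ends lies in $H_i$. Altogether $F_i\le|X\cap H_i|\le k$.

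Call an edge of $R$ ordinary if each end lies in the set $Z_j'$ of its color. All but $O(\varepsilon k)$ edges of $R$ are ordinary, and for them "stretched" and "reversed" agree. There are $O(k^4)$ cells. By Azuma's inequality, in each cell the number of stretched ordinary edges is within $\varepsilon k$ of its mean, with the required probability. This gives the first two claims.

Now take a cell with more than $\frac12\varepsilon^{2/3}k^2$ reversed edges between the sets $Z_j'$. It has $\Omega(\varepsilon^{2/3}k)$ stretched ordinary edges. Suppose that $F-k\mathbf 1=O(1)$ there, and take $i$ from (3). No ordinary edge of kind $i$ has a move. So there are $O(\varepsilon k)$ moves into color $i$, and hence $O(\varepsilon k)$ moves out of it.

Since $Z'_{i+1}$ precedes $Z'_{i+2}$, one of them, say $Z_j'$, has all drifts at most $\frac12$. On each stretched ordinary edge between colors $i$ and $j$ that is not safe, the end of color $i$ moves with probability at least $c/2$. By Chernoff's bound we may assume that there are only $O(\varepsilon k)$ such edges. Then there are $O(\varepsilon k)$ moves out of color $j$, and so $O(\varepsilon k)$ stretched edges of kind $j$. This contradicts the lower bound above.

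Thus $F$ is far from $\mathbb R\mathbf 1$ in all these cells. It varies by a bounded amount around any vertex, and the third claim follows. ∎

The exceptional probability is $o(D)$ whenever $D>0$, and we ignore it. A *zero* is a vertex of positive index. There is always at least one.

**Skeletons.** Let $p$ be tame. Call $x\in Y$ *long* if $|d(x)|\ge\xi$; core points are never long. We consider three *roles*. In each of them, adding core points gives a triangle around $p$. The *supply* of a role is $\mathbf 1$ minus the vectors $e_j$ of the colors to be added.

- A point $x$ with $u=|\varphi(x)-i|\le1-\xi$ can *serve as $i$*. We add points of $Z_{i+1}$ and $Z_{i+2}$ that form a good edge. The supply is $e_i$, and a fraction $1-u-O(\delta)$ of the choices works.
- A point $x\in Y$ in zone $j$ with $u=|d(x)|\in[\xi,1-\xi]$ can be *thin*. We add two points of $Z_j$, one on each side of the line $xp$. The supply is $\mathbf 1-2e_j$, and there are $u(1-u)|Z_j|^2$ choices.
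- A stretched edge with no long end can be a *pair*. We add a point of $Z_j$, where $j$ is the color of either end. The supply is $\mathbf 1-e_j$, and a fraction $1-O(\xi)$ of the choices works.

In a tame cell, the moves determine roles. A long point that moves serves as the kind of its edge. If a point moves and is not long, then the other end becomes thin if it is long; otherwise the edge becomes a pair. All remaining points of $Y$ serve as their own color, and $v$ serves as $t$. By (6), no point receives two roles. The total supply is $F$.

A *skeleton* $S$ consists of a tame vertex $p$ and roles for all points other than its ends. The total supply must be $(k-1)\mathbf 1$ at a crossing and $k\mathbf 1$ at a point of $X$. The *pieces* of $S$ are its pairs, its thin points, and the points of $Y$ that serve as another color. We require their number $m=m(S)$ to be $O(\delta k)$, as in Lemma 9. The skeleton is *rainbow* if it has no pieces and no monochromatic segment.

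Let $\mathcal P(S)$ be the set of Tverberg partitions with the following parts:

- the two segments, or the single point, at $p$;
- the pieces, and $v$ if it is not an end, each completed by core points as above;
- rainbow triangles containing $p$.

Such a partition determines $S$, so these sets are disjoint. Put $n(S)=|\mathcal P(S)|/(k!)^2$.

**Lemma 10.** *Every zero has a skeleton which retains all roles that are constant around it.*

*Proof.* At a crossing, both segments carry a jump. No end lies in a pair. Indeed, the core end of a leg has rank between $\xi$ and $1-\xi$. If an end of an edge of $R$ through $p$ formed a pair with the third vertex, then the other end would be forced and there would be no jump. The only exception is that this edge itself may be a pair. It follows that the two ends of each segment supply at most $\mathbf 1$, coordinatewise, in every adjacent cell.

At a point $x\in X$, we charge the moves of pairs containing $x$ to $x$. Then $x$ supplies at most $\mathbf 1$.

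Any other point whose role varies around $p$ is a partner of an end and has $\xi\le|d|\le1-\xi$. If it lies in zone $j$, it can supply $\mathbf 1-e_j-e_i$ for each $i$. Give it the provisional supply $\mathbf 1-e_j$. By (1), the total is then at least $(k-1)\mathbf 1$, respectively $k\mathbf 1$, in each coordinate. The excess equals the number of varying points, so it can be removed by choosing their roles. ∎

We make one adjustment. Suppose that $p=x\in Y$, that the skeleton is rainbow, and that the edge between the partners of $x$ is reversed. This edge is not stretched, so both partners are long and lie in zone $\operatorname{col}x$ in the wrong order. We let each serve as the color of the other. The skeleton is then no longer rainbow.

Count the supplies in a rainbow skeleton at a crossing. Either its segments have different kinds and $t$ is the third color, or one segment is a cut of $v$ in zone $\kappa$ and the other has kind $\kappa$.

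A handover to $x$ is *outer* if $t=\operatorname{col}x$. By Lemma 8, outer handovers are wild. A crossing of edges $s,s'$ of kinds $\kappa,\kappa+1$ is *inverted* if $\det(s,s')<0$.

**Lemma 11.** *Consider a zero with a rainbow skeleton. If it has no handover, then $K(R)\ne\emptyset$. If it has a handover but no outer one, then it is an inverted crossing.*

*Proof.* A zero at a point of $X$ lies in $K(R)$, by the adjustment above. At a crossing without handover, no role varies outside the ends, and one adjacent cell has no moves at all.

A handover of kind $\kappa$ has a jump parallel to that of a cut in zone $\kappa$. So at a zero with a handover, the segments have kinds $\kappa$ and $\kappa+1$. Put $A=e_\kappa-e_t$ and $B=e_{\kappa+1}-e_t$, so that $\det(A,B)>0$.

Cross both edges from left to right. The first jump is $-B$ at a handover, and $A$ or $A-B$ otherwise. The second is $-A$ at a handover, and $B$ or $B-A$ otherwise. If there is a handover, the determinant of the two jumps is at most $0$. By (2), the crossing is inverted. ∎

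**Counting.** A skeleton $S$ *fits* $\omega$ if the following hold.

1. Each segment of $S$ is a cut, or an edge of $R$ without a forced end.
2. Call these edges, the other ends, and the pieces *objects*. No triangle of $R$ meets two objects. In a triangle that meets one, all remaining vertices are core points.
3. For some choice of modes, the roles around $p$ are those of $S$.

As in Lemma 11, a rainbow skeleton can fit only if $K(R)\ne\emptyset$.

Consider a zero satisfying condition 2 whose segments are cuts, edges of $R$, or wild handovers. For each handover leg from $x$ to a core point $z$, exchange $z$ in $R$ with the partner of $x$ of the same color. This gives $\omega'$. The zero is *proper* if its skeleton fits $\omega'$. All other zeros are *improper*.

A piece is *flexible* if it is a pair, a thin point, a leading point with $|d|<0.7$, or another point with $|d|<0.8$. Let $f=f(S)$ be the number of flexible pieces.

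Apply Lemma 6 to the motion from the point that defined $\chi_0$ to a point near $p$. With at most $L_1$ exceptions, a piece that is not flexible serves as a color lower than its own. Here the second part of the lemma covers a point lying between its own cut and the middle of the zone. A flexible piece raises the total height by at most $2$. The total supply is balanced, so
$$f\ge m/3-O(L_1+1). \tag{7}$$

The next two lemmas are proved in Section 5. The constant $C$ depends only on $L_1$.

**Lemma 12.** *Let $\mu(S)$ be the product of $1-|d(x)|$ over the thin points of $S$. Uniformly in $S$:*

1. *$S$ fits $\omega$ with probability at most $(1+o(1))^{m+1}\,n(S)/\mu(S)$.*
2. *$S$ is the skeleton of a zero with probability at most $Ce^{-cm/10}\,n(S)$.*
3. *$S$ is the skeleton of an improper zero with probability $o(1)\,n(S)$.*
4. *$S$ is the skeleton of a zero that has a wild handover, or a thin point with $|d|>\sqrt\xi$, with probability at most $Cc\,n(S)$.*

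**Lemma 13.** *If $D\to0$, there is a family of at least $(1-D-o(D))(k!)^2$ Tverberg partitions, called primary, that is disjoint from $\mathcal P(S)$ whenever $S$ is not rainbow or is at an inverted crossing. If $D=0$, then $T(X)=(k!)^2$ and no part of a Tverberg partition repeats a color.*

## 4 Proof of Theorems 2 and 3

If one of the theorems failed for infinitely many $q$, the counterexamples would form a sequence as in Section 2. By Lemma 13, it suffices to choose $v$ and the coloring so that $D=0$ for all large $k$.

**Choice of the coloring.** First apply Section 3 to $v_0$ and $\chi_0$, with $V=\emptyset$ and $c=0.01$. Since $\sum_S n(S)\le1$, Lemma 12 gives an absolute constant $M_0$ such that, with probability at least $\frac12$, some zero has $m\le M_0$.

Let $L_0$ be a large absolute constant. With probability at least $0.9$, every $0.3$-list of length at least $L_0$ has, among its first $L_0$ points, more than $M_0+12$ whose partners are both core points of rank at most $0.3$. If such a point has $|d|\ge0.3$ at a zero, then it is a piece or shares a triangle with an end. By Lemma 5, there is therefore a tame point $p_0$ at which at most $6L_0$ points have $|d|\ge0.3$.

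Let $L$ be a large absolute constant, to be fixed at the end. Choose sets $E_i$ with $E\cap H_i\subset E_i\subset E$ and $|E_i|=k-|Z_i|$. For $x\in E$ put
$$g(x)=\sum_{i:\,x\in E_i}e_i-e_{\chi_0(x)},$$
omitting the last term for $v_0$. These vectors come from a fixed finite set and add up to $0$. By Dickson's lemma, $E$ splits into zero-sum blocks of bounded size.

Let $V$ be the union of the blocks that contain $v_0$ or one of the first $L$ points of $E$ in a $0.8$-list of $\chi_0$. Its size is bounded in terms of $L$. It satisfies the hypothesis of Lemma 7, with $\chi_0$ as the coloring outside $V$.

Apply Lemma 7 for each $a\in[0.4,0.6]^3$. At $p_0$, the $a$-types on $V$ differ from $\chi_0$ in at most $6L_0+1$ points. At $p^*$, each type occurs as often as the corresponding color of $\chi_0$, up to one point. So the total height of $V$ drops by $O(L_0)$ on the way from $p_0$ to $p^*$. By Lemma 6, the new coloring differs from $\chi_0$ in at most $L_1=O(L_0)$ points. This bound does not depend on $L$.

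The number of possible outcomes is bounded in terms of $L$. Hence a set $J$ of triples $a$, of measure bounded below, gives the same point $v$ and the same coloring. After a cyclic renaming we may also assume that $p^*=v$ or that $p^*$ lies on the cut of $v$ in zone $2$. We use this $v$, this coloring and this $V$ from now on.

Suppose that the cuts of $v$ form a triple in $J$. Lemma 6, applied to the motion from $p^*$, gives heights at every generic tame point. They are constant around any vertex that is not on a cut of $v$. We have:

- **(H1)** If a leading point has drift at least $0.7$ along an edge, then the kind of the edge is lower than the color of the point. Near the cut of a leading point, its color is the highest.
- **(H2)** No color other than $2$ is lower than $t$.
- **(H3)** If a point of $Y$ that is not leading has $|d|\ge0.8$, then so do at least $L-L_1$ leading points.

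Here (H1) is Lemma 6, and (H3) is Lemma 5. For (H2), note that on leaving its cut, $v$ takes the lower of the types $0$ and $1$, and afterwards only descends. If $p^*=v$, then $v$ lies straight behind the moving point, and the proof of Lemma 6 shows that this is the lowest type.

Assume now that $D>0$ along a subsequence. We may assume that one of two cases holds.

- **Case I:** $D$ is bounded away from $0$. Let $\Omega$ be the set of all $\omega$, and let the *pool* consist of all Tverberg partitions.
- **Case II:** $D\to0$. Let $\Omega$ be the event $K(R)=\emptyset$, and let the pool consist of the Tverberg partitions that are not primary.

Call $S$ *pooled* if $\mathcal P(S)$ lies in the pool. By $T(X)\le(k!)^2$ and Lemma 13, in both cases
$$\sum_{S\text{ pooled}}n(S)\le(1+o(1))\Pr[\Omega],\qquad \Pr[\Omega]=O(D). \tag{8}$$

**Step 1: One skeleton for each $\omega$ exhausts the pool.** *To every $\omega\in\Omega$, outside a set of probability $o(D)$, one can assign a pooled skeleton that fits it, called principal, with the following property. For each fixed $M$, the expected number of non-principal pooled skeletons with $m\le M$ that fit $\omega$ is $o(D)$.* The expectation is over all $\omega$, including those outside $\Omega$.

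Fix $\omega\in\Omega$. We first show that all zeros have pooled skeletons with probability $1-O(c)$. This is trivial in Case I. In Case II, by Lemmas 11 and 13, we only have to exclude rainbow zeros with an outer handover. We use the following observation.

> $(*)$ Given a line and a family of convex sets, at most two of the sets can be the only one that misses some point of the line.

Indeed, of three such points the middle one would lie in all the sets.

Fix three triangles that witness $K(R)=\emptyset$. At a rainbow zero, only triangles with a handover fail to contain $p$. So one of the three has a handover. Suppose that their nine edges are normal. Then $p$ lies on one of at most $18$ legs determined by $\omega$. Apart from the triangle of this leg, the triangle with the outer handover is the only one that misses $p$. By $(*)$, it is one of at most $36$ triangles determined by $\omega$. Outer handovers are wild, so the probability is $O(c)$.

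Next sum parts 2–4 of Lemma 12, using (8). Outside a set of probability $O(c)D$, every $\omega\in\Omega$ is fitted by a pooled skeleton with $m\le M(c)$ and $\mu=1-o(1)$. Fitting does not depend on $c$. Let $c\to0$ and $M(c)\to\infty$ sufficiently slowly, and choose one such skeleton as the principal one.

By (8) and part 1 of Lemma 12, the expected sum of $\mu(S)$ over all fitting pooled skeletons with $m\le M(c)$ is at most $(1+o(1))\Pr[\Omega]$. The principal skeletons already contribute $(1-o(1))\Pr[\Omega]$. Every fitting skeleton has $\mu\ge10^{-m}$, and the claim follows.

**Step 2: A minimal family.** The *level* of $\omega$ is the number of incidences between leading points and edges of $R$ that are not safe. A fitting skeleton is *fragile* in each of two cases:

- it is not rainbow;
- its segments are edges of $R$, one of them is safe, and the color of its leading end is the kind of the other.

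Let $\mathcal F_\ell$ be the set of $\omega$ that have level $\ell$, have the cuts of $v$ in $J$, and have a fragile principal skeleton.

Take $R$ with $K(R)=\emptyset$, and fix three witnessing triangles. Go through the leading points outside them. Exchange each of their partners with a core point of rank in $[0.7,0.8)$, taken from a triangle that is no witness and has no leading point. Each exchange can be made in at least $k/20$ ways and undone in at most $k$ ways. The number of exchanges is bounded.

So the probability that $K(R)=\emptyset$ and the level is at most $18$ is at least a constant times $D$. The cuts of $v$ are independent of $R$. If $K(R)=\emptyset$, then no fitting skeleton is rainbow. After passing to a subsequence, we therefore find $\ell\le18$ with
$$\liminf \Pr[\mathcal F_\ell]/D>0,\qquad \Pr[\mathcal F_{\ell'}]=o(D)\ \text{ for all }\ell'<\ell. \tag{9}$$

A leading point with two safe edges moves whenever $|d|\ge0.8$. So for level at most $18$, (H3) gives the following for every zero and every fitting skeleton:
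$$\text{if a non-leading point has } |d|\ge0.8 \text{ in a cell at } p,\text{ then } m\ge L-L_1-30. \tag{10}$$

**Step 3: Destroying the principal skeleton.** From now on $c=0.01$. *Let $\omega\in\mathcal F_\ell$ have the principal skeleton $S$. With probability at least an absolute constant $c_0>0$ over the modes, both of the following hold:*

- *(a) $S$ is not the skeleton of a proper zero without handover;*
- *(b) no zero with a rainbow skeleton has an outer handover.*

We achieve this by prescribing the modes and preferred ends of an absolutely bounded number of edges.

*Proof of (a).* If $S$ has a flexible piece, we prescribe the mode of its edge so that the piece gets its other role.

Otherwise $m=O(L_1)$ by (7). By (10), only leading points have $|d|\ge0.8$ near $p$. Let $\sigma$ be the sum of the values of the moves of the pieces. By (H1), each of these moves descends.

Consider a segment of $S$ that is an edge of $R$, of kind $\kappa$. Call it *free* if on its stretched side both drifts are below the ranges of the wild thresholds. A free edge is not safe. By making it wild, we can give it either of the two jumps $e_\kappa-e_i$. An edge that is not free is made normal, and its jump then descends by (H1).

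By (2), it is enough to make the two jumps parallel. We go through all cases.

1. *$p$ is a point of $X$.* Then $S$ has pieces. If $p=v$, the supplies give $\sigma=0$, which is impossible. If $p=x\in Y$, they give $\sigma=e_{\operatorname{col}x}-e_t$. This is impossible too, since $\operatorname{col}x$ is highest by (H1).

2. *A segment is the cut of a point $x\in Y$.* Then $i=\operatorname{col}x$ is highest, and $t\ne i$ by (H2). The point $x$ moves out of color $i$. Only the other segment can provide a move into it. So $F_i\le k$ around $p$, and $p$ is no zero by (1).

3. *The segments are a cut of $v$ in zone $j$ and an edge of kind $\kappa$.* Here $S$ has pieces and $\sigma=e_j-e_\kappa$, so $h_j<h_\kappa$. Thus $e_\kappa-e_j$ does not descend. The edge has, or can be given, its other jump, which is parallel to that of the cut.

4. *The segments are two edges of the same kind $\kappa$.* Here $e_t+\sigma=\mathbf 1-2e_\kappa$. Some piece moves out of $\kappa$, so $\kappa$ is not lowest. At most one of the two possible jumps descends. Hence both edges can be given the same jump.

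5. *The segments are edges of different kinds $\kappa,\kappa'$, and $S$ has pieces.* Here $e_t+\sigma=e_j$, where $j$ is the third color. So $h_j<h_t$, and $j$ is lowest by (H2). No move out of $j$ descends. Hence both jumps can be made $\pm(e_\kappa-e_{\kappa'})$.

6. *$S$ is rainbow.* The safe edge has the descending jump $e_\kappa-e_{\kappa'}$, where $\kappa'$ is the kind of the other edge. If $e_{\kappa'}-e_t$ also descended, two colors would be lower than $t$, contrary to (H2). So the other edge has, or can be given, the jump $e_{\kappa'}-e_\kappa$.

We have prescribed at most two edges. If one of them is a wild edge of kind $2$, then the other has kind $2$ or is safe.

*Proof of (b).* Reveal the thresholds of the prescribed wild edges of kind $2$. They give at most four legs. For each leg, consider the triangle of its edge. Consider also each triangle that is the only other one not having some point of the leg in its interior. By $(*)$, these are at most $12$ triangles in all.

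In these triangles, make all edges of kinds $0$ and $1$ wild unless they are safe, and let them prefer the end whose color is not $2$. Finally, make all remaining edges at leading points normal; at most $18$ of them are not safe.

Suppose that a rainbow zero has an outer handover to $x$. This handover is wild, and $x$ is leading by (10). By (H1) and (H2), its edge has kind $2$. So the handover is one of our four legs, and its jump is $\pm(e_0-e_1)$.

The other segment has the kind $\kappa\notin\{2,t\}$, and $h_\kappa>h_t>h_2$. By (H1) and (10), all drifts along edges of kind $\kappa$ are below the ranges of the wild thresholds. So the edge of $R$ responsible for the second jump has no forced end, is not safe, and is reversed in a cell at $p$. All triangles other than its own and that of $x$ have $p$ in their interior.

This edge is therefore one of those just prescribed. It is wild, so the second segment is the edge itself, and its jump is $\pm(e_0-e_1)$. The index is $0$, a contradiction. This proves (b).

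**Step 4: The contradiction.** With probability at least $c_0\Pr[\mathcal F_\ell]$, we have $\omega\in\mathcal F_\ell$ together with (a) and (b). Take a zero, with skeleton $S'$. It is pooled: in Case II this follows from (b) and Lemmas 11 and 13.

Fix a large $M$. By Lemma 12 and (8), the probability that the zero is improper or has $m>M$ is at most $o(D)+O(e^{-cM/10})D$. If it is proper with $m\le M$ and has no handover, then $S'$ fits $\omega$ and is not principal, by (a). By Step 1, this has probability $o(D)$.

There remain the proper zeros with $m\le M$ and one or two handovers. Then $S'$ fits $\omega'$. Given $\omega'$ and $S'$, we recover $\omega$ by naming the handovers and the former partners. Each former partner can be named in at most $k$ ways, and each handover needs a particular threshold, which has probability $O(1/k)$. Moreover, each flexible piece gets its role with probability at most $1-c/2$. Thus the probability of these zeros is at most
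$$O(1)\cdot\mathbb E\sum_{S'}(1-c/2)^{f(S')},$$
where the constant is absolute, the expectation is over $\omega'$, and the sum runs over the skeletons that can arise in this way.

By Step 1, skeletons that are not principal for $\omega'$ contribute $o(D)$. Suppose that $S'$ is principal for $\omega'$.

If some handover is to a leading point, then its leg is a safe edge of $\omega'$, and the level has dropped. By (b), the skeleton $S'$ is fragile for $\omega'$. So $\omega'\in\mathcal F_{\ell'}$ for some $\ell'<\ell$. This contributes $o(D)$ by (9).

If no handover is to a leading point, then the level is unchanged. By (10) and (7), we have $f(S')\ge L/4$ for large $L$. In particular $S'$ is not rainbow, so $\omega'\in\mathcal F_\ell$.

Altogether,
$$c_0\Pr[\mathcal F_\ell]\le O(1)\,(1-c/2)^{L/4}\Pr[\mathcal F_\ell]+O(e^{-cM/10})\,D+o(D).$$
Neither $c_0$ nor the first implied constant depends on $L$. Fix $L$ so that the first term on the right is at most $\frac12c_0\Pr[\mathcal F_\ell]$. For large $M$ the inequality then contradicts (9). Hence $D=0$ for all large $k$, and both theorems follow. ∎

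## 5 Counting results

*Proof of Lemma 12.* Fix $S$. Call a triangle of $R$ *active* if it contains an end or a point of a piece, and call its other vertices *companions*. In each event of the lemma, the inactive triangles contain $p$ and the companions can serve as their own colors. Also, the pairs of $S$ are edges of $R$, and each segment is an edge of $R$ or a leg.

The *pattern* of $R$ records which ends and points of pieces share a triangle. Fix a pattern with $a$ active triangles. We turn $R$ into a member of $\mathcal P(S)$ in three stages.

1. Complete the pieces, and $v$ if it is not an end, using $b$ core points in all. Take these points from distinct inactive triangles that consist of core points. Dissolve those triangles and the active ones. The supplies are balanced, so this leaves the same number $N$ of loose points in each color.
2. Put each loose point in place of the vertex of its color in a further triangle of core points, so that this triangle still contains $p$.
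3. Group the $3N$ displaced vertices, in a fixed order, into $N$ rainbow triangles. We restrict the choices in stage 2 so that these triangles contain $p$.

Only $O(\delta k)$ triangles are unavailable at any time. Let $\alpha$ be the product of the success fractions of the roles in stage 1, and let $r$ be the number of companions in $E$. Since $\delta=\xi^{10}$, the number of choices is at least
$$(1-o(1))^{m+1}\,k^{b+3N}\,\alpha\,(\xi/2)^r .$$
Conversely, $R$ and the choices are determined by the resulting partition, the list of the $3N$ loose points, and the list of the $N$ new triangles. Each entry of these lists has at most $k$ values.

Let $\rho$ be the probability, given the active triangles, that the cuts, thresholds and modes produce the required roles and legs. Then the event and the pattern together have probability at most
$$(1+o(1))^{m+1}\;n(S)\;k^{N-b}\,\alpha^{-1}\;\mathbb E\big[\rho\,(2/\xi)^r\big], \tag{11}$$
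where the companions are now uniformly random in their colors.

Counting triangles gives $N-b=a-m-\iota$. Here $\iota=0$ if $p=v$; $\iota=2$ if $p$ is a crossing and $v$ is not an end; and $\iota=1$ otherwise.

Suppose first that no triangle meets two objects and that all companions are core points. Then $N-b$ is the number of segments that are not edges of $R$. We assign one factor $k$ to each of them. The expression $k^{N-b}\alpha^{-1}\mathbb E\rho$ now splits into the following factors, each up to $1+o(1)$.

- *A pair* gives at most $1$.
- *The point $v$, or a piece in the zone of its own color,* gives at most $1$. Indeed, the probability that the cut produces its role equals the success fraction.
- *A one-point piece with $u=|d|\le1$* must be forced or lie on a stretched edge. This has probability $(1+o(1))u$. So the factor is at most $1$, or $1/(1-u)$ if the point is thin.
- *An edge of $R$ or a cut* gives at most $1$.
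- *A normal threshold leg* of rank $u$ has probability $O(1/(ku\log(1/\xi)))$. It needs a stretched edge, which has probability $u+O(\delta)$. So it gives $o(1)$. A forcing leg needs an edge that is not stretched, and gives $o(1)$ in the same way.
- *A wild threshold leg* gives $O(c)$.

This proves part 1.

For the other parts, the modes must also produce the roles. For a flexible piece this has probability at most $1-c/2$. A thin point with $u>\sqrt\xi$ needs a wild edge and $u<0.9$, so its factor is at most $11c$. Every flexible piece therefore gives at most $1-c/3$. By (7), the product is at most $Ce^{-cm/10}$, with an additional factor $O(c)$ in part 4.

It remains to bound the other contributions.

- A companion lies in $E$ with probability $O(\delta)$. This increases the factor of its triangle by at most $O(\xi^{-5})$.
- The exchange that defines $\omega'$ creates a stretched edge between core points with probability $O(\delta)$.
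- Merging two objects into one triangle lowers $a$ by one and costs at most $O(\xi^{-5})$. There are at most $(m+4)^{2j}/j!$ patterns with $j$ mergers, and $(m+4)\xi^{-5}/k=o(1)$.

In total, these add $o(1)(m+1)(1+o(1))^m$ times the preceding bound. Together with the normal threshold legs and the forcing legs, they cover all improper zeros. Parts 2–4 follow. ∎

*Proof of Lemma 13.* Suppose that $K=K(R)$ is not empty. By general position it is a convex polygon with interior. It lies in $\Theta$, because each $H_i$ has fewer than $k$ points.

*Primary partitions.* Let $p$ run counterclockwise around $\partial K$. While $p$ is on an edge of $R$, let $\hat z$ be the third vertex of its triangle. At each corner, stop $p$ and move $\hat z$ linearly from its old value $z$ to its new value $z'$.

Whenever $p$ lies on the segment from $v$ to $\hat z$, we obtain a Tverberg partition. On a side $xy$ its new parts are $\{x,y\}$ and $\{v,\hat z\}$. At a corner they are $\{v,z,z'\}$ and the two segments or the single point at $p$.

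Call this partition *primary* if the angle from $v-p$ to $\hat z-p$ is increasing as it passes $\pi$. If $v\in K$, we also call $R\cup\{\{v\}\}$ primary.

A primary partition determines $R$. This is clear unless $z$ and $z'$ have the same color. In that case the condition $\det(z-p,z'-p)>0$ tells which of them belongs to which segment.

In a primary partition, only the part containing $v$ can repeat a color. So it does not lie in $\mathcal P(S)$ if $S$ is not rainbow. If $S$ is rainbow and inverted, then $z'z$ is a good edge, and $\det(z-p,z'-p)<0$. Again the partition is not primary.

At a corner where an edge $s$ is followed by an edge $s'$, let $Q$ be the cone to the left of both. Call the corner *bad* if the segment $zz'$ meets the opposite cone. A corner at a point of $Y$ is never bad.

If no corner is bad, then $\hat z-p$ never points directly away from a fixed interior point of $K$. So it has winding number $1$. The vector $v-p$ has winding number $1$ if $v\in K$, and $0$ otherwise. Hence
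$$\#\{\text{primary partitions of } R\}=1+\#\{\text{decreasing passages through }\pi\}. \tag{12}$$
It remains to show that bad corners have probability $o(D)$.

*A reference point.* Fix a small $\eta>0$. With probability bounded below, the first points of the six $\eta$-lists all have core partners of rank at most $\eta$. Since $D\to0$, this happens together with $K\ne\emptyset$ and with part 1 of Lemma 9. Take a generic point $o$ in such a set $K$. It is tame, and those first points have $|d|<\eta$ at $o$. By Lemma 5, all points of $Y$ have $|d|<\eta$ at $o$. In particular, the three colors occupy disjoint arcs around $o$.

Call an edge *fatal* if it is reversed at $o$ and some point $w$ of the third color lies to its right. Let there be $\gamma k$ fatal edges.

For a fatal edge $xy$, the cone at $o$ spanned by $o-x$ and $o-y$ lies to the right of $xy$. It contains all but $O(\eta k)$ points of the colors of $x$ and $y$. If $R$ contains $xy$ and both partners of $w$ lie in this cone, then $K=\emptyset$. So, given that $R$ contains $xy$, we have $K=\emptyset$ with probability $1-O(\eta)$.

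Bonferroni's inequality, applied to any $j\le k/10$ fatal edges, gives $D\ge j/(2k)$. Hence $\gamma\le2D$. It follows that
$$\Pr[K\ne\emptyset\text{ and } R \text{ has a fatal edge}]=O(\eta D).$$

*Bad corners.* Seen from a bad corner $p$, the counterclockwise order of the six points is
$$\text{head of } s,\quad z,\quad\text{head of } s',\quad\text{tail of } s,\quad z',\quad\text{tail of } s' .$$
There are three cases.

(i) $\operatorname{col}z'=\operatorname{col}z-1$. If $o\in Q$, the line $op$ separates the first three of these points from the last three. It then splits all three colors, which is impossible for three disjoint arcs. So $s$ or $s'$ is reversed at $o$. This edge is fatal, with the tail of $s'$, respectively the head of $s$, as $w$. This case has probability $O(\eta D)$.

(ii) $\operatorname{col}z'=\operatorname{col}z$. The rainbow triangles $s\cup\{z'\}$ and $s'\cup\{z\}$ are oriented clockwise, so each of them has a fatal edge. Suppose that $s$ and $s'$ are not fatal. Then $R$ contains two disjoint edges that arise from two fatal edges by exchanging ends of the same color. This has probability $O(\gamma^2)=O(D^2)$.

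(iii) $\operatorname{col}z'=\operatorname{col}z+1$. Now $zz'$ is an edge. The cone $Q$ lies strictly to its right, and $p$ is the unique point of $Q$ closest to the line $zz'$. Choose any third triangle of $R$, in $k-2$ ways. Regroup the nine points into three rainbow triangles that contain $s$, $s'$ and $zz'$, in this order. The resulting partition $R'$ has $K(R')=\emptyset$.

Fix $R'$ and the kind of $s$. The ordered triple of new triangles determines $R$, the corner and the third triangle. Suppose that two such triples, with corners $p_1$ and $p_2$, share triangles only in equal positions. Each $p_i$ lies in all triangles outside its own triple. So $p_1\in Q_2$ and $p_2\in Q_1$. Then $p_1$ is not in the last triangle of the second triple, so the two triples have the same last triangle. The closest point property gives $p_1=p_2$, and the triples coincide.

Now assign to each triangle of $R'$ a random position among the three. Each triple is consistent with this assignment with probability $1/27$, and at most one is consistent at a time. So there are at most $27$ triples. The expected number of corners in case (iii) is therefore at most $81D/(k-2)$.

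As $\eta$ was arbitrary, bad corners have probability $o(D)$. With (12), this proves the first claim.

If $D=0$, the same bounds show that there are no bad corners. By (12) and $T(X)\le(k!)^2$, all Tverberg partitions are primary, there are exactly $(k!)^2$ of them, and no passage is decreasing. Suppose that a primary partition had a part $\{v,z,z'\}$ with $\operatorname{col}z=\operatorname{col}z'$. Since $D=0$, every rainbow triangle is oriented counterclockwise. So exchanging $z$ and $z'$ in $R$ keeps $p$ as a corner and produces a decreasing passage. This is a contradiction. ∎

## 6 Sets without three clusters

We combine the triangle count of Boros and Füredi [5] with Birch's cyclic construction [2]. Matchings are counted through the entropy of a fractional matching, an idea found in [7, 12].

*Proof of Proposition 4.* Suppose that there is no such cover, and put $n=3k+1$. We choose constants in the following order: $\gamma$ and $\beta$ small in terms of $\varepsilon$, then $\beta'$ small, then $\Lambda$ large, then $B$ large.

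*A fixed point.* Consider vectors $t\in[-\Lambda,\Lambda]^X$ with $\sum t_x=0$. Put $w_x=e^{t_x}$ and $W=\sum w_x\ge n$. Let $\zeta$ be a centered Gaussian vector whose variance is tiny in terms of $X$. Let $\nu_t$ be the mixture of the laws of $x+\zeta$ with weights $w_x/W$. Summing over the triangles $\Delta$ spanned by $X$, put
$$G(p,t)=\sum_\Delta\Pr[p+\zeta\in\Delta]\prod_{x\in\Delta}w_x .$$
The function $\log G$ is convex in $t$. The half-plane depth of $p$ with respect to $\nu_t$ is continuous, and it is quasi-concave in $p$. By Kakutani's theorem there is a pair $(p,t)$ such that $p$ is a deepest point of $\nu_t$ and $t$ minimizes $G(p,\cdot)$.

*The value of $G$.* For a directed line through $p$, let $s$ be the difference of the $\nu_t$-masses of its two sides. By the centerpoint theorem, $\sigma=\max|s|\le\frac13$. Count the triangles that miss $p$ by their first vertex and by their last vertex. This gives
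$$G/W^3=\tfrac1{24}-\tfrac18\int s^2\,d\nu_t+o(1),$$
where $s$ is evaluated on the line from $p$ to the point of integration.

If $\sigma>0$, then three half-planes of minimal mass through the deepest point $p$ cover the plane. So $s$ traverses $[-\sigma,\sigma]$ six times during a full turn. Hence
$$\int(\sigma^2-s^2)\,d\nu_t\ge\tfrac14\oint(\sigma^2-s^2)\,|ds|\ge2\sigma^3,$$
and
$$G/W^3\ge\tfrac1{24}-\tfrac18\sigma^2+\tfrac14\sigma^3-o(1).$$
This polynomial decreases strictly on $[0,\frac13]$ to the value $\frac1{27}$.

If $G<(1+\gamma)k^3$, then both $W/n$ and $3\sigma$ are close to $1$. Then $\sum|w_x-1|$ is small compared with $n$, and the three minimal half-planes form a forbidden cover. Therefore $G\ge(1+\gamma)k^3$. Also $G\le G(p,0)\le n^3/6$, and so $W\le2n$.

*A fractional matching.* Normalize the terms of $G$ to a probability distribution $\mu$ on triangles. Its marginals are
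$$\mu_x=\partial\log G/\partial t_x=O(w_x/n).$$
By minimality there is a $\lambda$ such that $\mu_x\le\lambda$ if $t_x>-\Lambda$, and $\mu_x\ge\lambda$ if $t_x<\Lambda$.

If some $t_x$ were equal to $-\Lambda$, all marginals would be $O(e^{-\Lambda}/n)$, whereas their sum is $3$. So this does not occur. At most $2ne^{-\Lambda}$ points have $t_x=\Lambda$. It follows that
$$\mu_x\le\lambda\le(1+O(e^{-\Lambda}))/k\quad\text{for all }x .$$
Moreover $\sum\mu_xt_x=\sum(\mu_x-\lambda)t_x\le0$. So the entropy of $\mu$ is at least $\log G$.

Move $p$ to a vertex of its cell, and set the ends of this vertex aside as parts. Restrict $\mu$ to the triangles on the remaining points that contain $p$. This changes $\mu$ by $o(1)$. On each of these triangles, $\mu$ is $(1+o(1))\prod w_x/G$.

*The depth of $p$.* Every half-plane through $p$ has total marginal at least $1$. So it contains at least $(1-O(e^{-\Lambda}))k$ points. We claim that it contains at least $(1+\beta)k$ points.

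Suppose that a half-plane $H$ has fewer. Then the triangles with two vertices in $H$ have $\mu$-mass $O(\beta)$. Let $\eta$ be small in terms of $\varepsilon$. Since $\sum|t_x|\le2W\le4n$, all but $\eta^3n$ points have $t_x\ge-4\eta^{-3}$. For small $\beta$, there are therefore only $O(\eta^3n^3)$ triangles around $p$ with two vertices in $H$.

Let $x_1$ and $x_2$ be the $\lceil\eta n\rceil$-th points of $H$ from its two angular ends. A point opposite to the wedge $x_1px_2$ lies in at least $\eta^2n^2$ of those triangles. So there are $O(\eta n)$ such points.

Take the two half-planes bounded by the lines $px_1$ and $px_2$ that avoid this wedge. Their numbers of points add up to at most $(2+O(\eta))k$, and each has at least $(1-\eta)k$ points. Together with $H$ they form a forbidden cover. This proves the claim.

*Counting partitions.* Divide the points around $p$ into $B$ arcs of nearly equal size. A *class* is the set of all triangles with one vertex in each of three given arcs. Call it *full* if all its triangles contain $p$. The full classes carry $\mu$-mass $1-O_\Lambda(1/B)$.

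Choose $n_A=\lfloor(1-\beta')k\mu(A)\rfloor$ triangles from each full class $A$, all pairwise disjoint. The bound on the marginals shows that this is possible, and that it leaves a fraction at least $\beta'-O(e^{-\Lambda})$ of each arc. Let $3j$ points remain, so that $j=(\beta'+O(e^{-\Lambda}))k$.

By Stirling's formula and the entropy bound, the number of choices is at least
$$e^{-o(k)}\prod_A\Big(\frac{|A|}{e^2n_A}\Big)^{n_A}\ \ge\ \Big(\frac{G}{e^2k}\Big)^{k-j}e^{-O_\Lambda(k/B)-o(k)} .$$

Every half-plane through $p$ contains at least $(1+\beta/2)j$ of the remaining points. Number these points cyclically. Let $\pi,\pi'$ be permutations of $\{1,\dots,j\}$ that preserve consecutive blocks of length about $\beta j/4$. Then all triangles $\{i,\ j+\pi(i),\ 2j+\pi'(i)\}$ contain $p$. This gives at least $(\beta j/30)^{2j}$ ways to complete a Tverberg partition.

Each partition arises at most $\binom kj$ times. Since $G\ge(1+\gamma)k^3$, we obtain
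$$T(X)\ge\Big(\frac ke\Big)^{2k}(1+\gamma)^k\exp\Big(-O\big(\beta'\log\tfrac1{\beta\beta'}\big)k-O_\Lambda(k/B)-o(k)\Big)>(k!)^2 .$$
This contradicts the hypothesis. ∎

## Final remarks

The proof gives no explicit value of $q_0$, and it says nothing about smaller $q$.

**Problem.** Prove Sierksma's conjecture in the plane for every $q$.

Step 3 of Section 4 uses the plane in an essential way. With only three colors, a single point $v$ gives enough control of the heights through (H2).

**Problem.** Does the conjecture hold in each fixed dimension $d\ge3$ for all sufficiently large $q$?

Theorem 3 is a necessary condition for equality. The examples in [6, 18] show that the extremal sets form a rich family.

**Problem.** Describe the extremal planar sets geometrically.

## References

1. I. Bárány and P. Soberón, *Tverberg's theorem is 50 years old: a survey*, Bull. Amer. Math. Soc. 55 (2018).
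2. B. J. Birch, *On 3N points in a plane*, Proc. Cambridge Philos. Soc. 55 (1959).
3. M. Blagojević and P. V. M. Blagojević, *The number of Tverberg partitions beyond prime powers*, arXiv:2610.32086.
4. P. V. M. Blagojević, B. Matschke and G. M. Ziegler, *Optimal bounds for the colored Tverberg problem*, J. Eur. Math. Soc. 17 (2015).
5. E. Boros and Z. Füredi, *The number of triangles covering the center of an n-set*, Geom. Dedicata 17 (1984).
6. B. Bukh, P.-S. Loh and G. Nivasch, *Classifying unavoidable Tverberg partitions*, arXiv:1611.01078.
7. B. Cuckler and J. Kahn, *Entropy bounds for perfect matchings and Hamiltonian cycles*, Combinatorica 29 (2009).
8. S. Gaubert and F. Meunier, *Carathéodory, Helly and the others in the max-plus world*, Discrete Comput. Geom. 43 (2010).
9. S. Hell, *On the number of Tverberg partitions in the prime power case*, European J. Combin. 28 (2007).
10. S. Hell, *On the number of Birch partitions*, Discrete Comput. Geom. 40 (2008).
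11. S. Hell, *Tverberg's theorem with constraints*, arXiv:0704.2713.
12. M. Kwan, R. Safavi and Y. Wang, *Counting perfect matchings in Dirac hypergraphs*, arXiv:2408.09589.
13. S. Na, *Sierksma's conjecture for nine points in $\mathbb R^3$*, Zenodo, 2026.
14. G. Sierksma, *Convexity without linearity; the Dutch cheese problem*, mimeographed notes, 1979.
15. P. Soberón, *An elementary proof of Sierksma's conjecture for seven points in the plane*, arXiv:2604.18485.
16. H. Tverberg, *A generalization of Radon's theorem*, J. London Math. Soc. 41 (1966).
17. A. Vučić and R. T. Živaljević, *Note on a conjecture of Sierksma*, Discrete Comput. Geom. 9 (1993).
18. M. J. White, *On Tverberg partitions*, Israel J. Math. 219 (2017).
19. *Asymptotically sharp bounds for the number of Tverberg partitions*, arXiv:2612.22686.
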